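# Absence of topological ergodicity breaking in the triangular-lattice Heisenberg antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relaxation of the classical triangular-lattice Heisenberg antiferromagnet is analyzed rigorously, with emphasis on its $Z_2$ topology. Two inequalities are proved at every positive temperature, with constants independent of the system size. The first gives a spectral gap, at least proportional to $n$, for all observables of spin $n\ge1$, so that the spin correlation time is finite. The second shows that no slow observable distinguishes the $Z_2$ winding sectors of a periodic sample. The sectors exchange in a bounded time under Langevin, Landau–Lifshitz–Gilbert and heat-bath dynamics. The proposed "spin-gel" state, in which ergodicity is broken topologically, therefore does not occur in this model.

**Keywords:** frustration, triangular lattice, $Z_2$ vortex, spin gel, spectral gap, ergodicity

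---

Frustrated magnets often remain disordered far below their Curie–Weiss temperature. The triangular-lattice antiferromagnets NaCrO$_2$ [1] and NiGa$_2$S$_4$ [2] are well-studied examples. Their spin dynamics slows down sharply at a finite temperature, although conventional long-range order does not appear. It is natural to ask whether the simplest model of these materials has a distinct, non-ergodic state at low temperature.

The ground state of that model is the 120-degree structure. Its order-parameter space is SO(3), which supports the $Z_2$ vortices of Kawamura and Miyashita [3]. Using mean-field and scaling arguments and simulations, Kawamura, Yamamoto and Okubo [4] placed a vortex-binding transition at $T_v\simeq0.285J$. They characterized the state below $T_v$, the spin gel, by two properties: the spin correlation length and time stay finite, and the absence of free vortices breaks ergodicity topologically.

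Numerical work has not settled the question. Simulations of an effective $RP^3$ model support a transition [5], while tensor-network studies of the related $RP^2$ model favor a crossover [6]. On the rigorous side, Polyakov's prediction [7] of exponential decay in the square-lattice ferromagnet was recently proved by OpenAI [8], by Ding, Huang and Yang [9], and by Li [10]. Oshikawa [11] reported a proof of faster-than-power decay for the $RP^2$ and $RP^3$ models. These theorems concern equal-time correlations of unfrustrated systems. As noted in ref. [11], a bound on spin correlations alone cannot exclude the spin gel.

In this Letter we decide both defining properties of the spin gel, for the frustrated model itself and at every $T>0$. The first holds and the second fails. The proof is self-contained and assumes neither correlation inequalities nor uniqueness of the Gibbs state.

We label sites by $x=(x_1,x_2)$ on an $L\times L$ torus, $L\ge3$, and orient the bonds $e=(x,y)$ along $(1,0)$, $(0,1)$ and $(1,-1)$. Distances are measured in the maximum norm, and $B(x,r)$ is the box of radius $r$ about $x$. The unit spins have the Gibbs measure

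$$
d\mu=\mathcal Z^{-1}e^{-H}dS,\qquad H=\sum_eH_e,\qquad H_e=U(S_x\cdot S_y),
$$

with $U(z)=Jz/T$. The proof allows any smooth $U$, which may also depend on the bond direction. Averages $\langle\cdot\rangle$ and norms $\|\cdot\|_p$ refer to $\mu$. We put

$$
D(f)=\langle|\nabla f|^2\rangle=\sum_x\langle|\nabla_xf|^2\rangle .
$$

Constants $C,c,\gamma>0$ depend on $U$ but never on $L$.

Let $g_\theta$ be the rotation by $\theta$ about the third spin axis $\hat z$, and define the $2\pi$ twist

$$
(\Theta S)_x=g_{2\pi x_1/L}\,S_x .
$$

In a vortex-free 120-degree texture, the local frame along a loop around the torus in the $x_1$ direction defines an element of $\pi_1(\mathrm{SO}(3))=Z_2$. The twist $\Theta$ reverses this winding parity. Local dynamics can reverse it only by carrying a vortex around the sample. Topological breaking of ergodicity thus means that the parity becomes a conserved label as $L\to\infty$. (See ref. [12] for the analogous metastability in XY chains.)

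Our results are the following two inequalities, valid for every $T>0$ and every $L$.

**(A)** *If a smooth function $f$ lies in the spin-$n$ sector of the global rotation group, $n\ge1$, then*

$$
D(f)\ge\gamma\,n\,\|f\|_2^2 . \tag{1}
$$

**(B)** *Every smooth function $f$, rotation invariant or not, satisfies*

$$
\|f\circ\Theta-f\|_1^2\le C\,D(f). \tag{2}
$$

We first show that a distant boundary induces very little spin current. We then decompose the global rotation into nearly local motions that preserve $\mu$, which gives (A). These motions are next used to carry a vortex around the torus, which gives (B). The consequences for dynamics come last.

We begin with Ward identities of the kind used by Aizenman and Simon [13]. Let $R_x=S_x\times\nabla_x$ and $R=\sum_xR_x$. A triple $F$ of functions or vector fields is called *covariant* if it transforms as a vector under global rotations. Then $R^aF^b=-\epsilon_{abc}F^c$, with a commutator on the left in the case of vector fields. For a vector field $V$ on configuration space put $\delta V=\operatorname{div}V-VH$, so that

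$$
\delta(fV)=Vf+f\,\delta V,\qquad \langle Vf\rangle=-\langle f\,\delta V\rangle . \tag{3}
$$

The spin current $j_e=R_yH_e=-R_xH_e$ is bounded and covariant. For a site function $\varphi$ and a bond function $A$, write

$$
d\varphi_e=\varphi_y-\varphi_x,\quad(\varphi A)_e=\varphi_xA_e,\quad R(\varphi)=\sum_x\varphi_xR_x,\quad j(A)=\sum_eA_ej_e ,
$$

and $|A|_2^2=\sum_eA_e^2$. Then $\delta R(\varphi)=-j(d\varphi)$, and

$$
\langle j^a(d\varphi)f\rangle=\langle R^a(\varphi)f\rangle , \tag{4}
$$

$$
R^a(\varphi)j^b(A)=-\epsilon_{abc}\,j^c(\varphi A)+\sum_ed\varphi_eA_e\,R_y^aj_e^b . \tag{5}
$$

From here through Eq. (12), averages are taken in a box of the infinite lattice with arbitrary frozen spins outside. Site functions are supported in the box, so Eq. (4) remains valid. All bounds are uniform in the frozen spins.

Equation (5) gives $|R^a(\varphi)j^a(d\varphi)|\le C|d\varphi|_2^2$ for each $a$. Taking $f=j^a(d\varphi)$ and then its cube in Eq. (4), we find

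$$
\|j^a(d\varphi)\|_4\le C|d\varphi|_2 . \tag{6}
$$

We also need a bound for currents that are not summed against a gradient. Consider the class of site functions supported in a given box of radius $10\ell$, with $|\varphi|\le1$ and $|d\varphi|\le1/\ell$. We claim that for $\varphi,\psi$ in this class

$$
\|j^a(\varphi\,d\psi)\|_2\le C. \tag{7}
$$

Let $M<\infty$ be the supremum of the left side, and put $I=j^3(\varphi\,d\psi)$ and $F=j^2(d\psi)$. By Eq. (5),

$$
R^1(\varphi)F=-I+O(1),\qquad R^1(\varphi)I=j^2(\varphi^2d\psi)+O(1).
$$

Equation (4) with $f=IF$ then gives

$$
\langle I^2\rangle=\langle F\,j^2(\varphi^2d\psi)\rangle-\langle j^1(d\varphi)IF\rangle+O(1+M).
$$

Since $\varphi^2/2$ belongs to the class, Eq. (6) and Hölder's inequality bound the right side by $C(1+M)$. Permuting the axes gives $M^2\le C(1+M)$, which proves Eq. (7).

We now use the non-commutativity of rotations to cancel a slow twist by spin waves of many wavelengths. This is the mechanism of ref. [7], and non-commuting spin waves also underlie ref. [8]. Here the amplitudes of the waves are themselves currents.

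Take $N$ scales $\ell_1=100$, $\ell_{i+1}=\ell_i^3$, and an integer $r\ge\ell_N^2$. We work in $B(0,4r)$. Let $\chi_x=\chi_*(x/r)$, where $\chi_*$ is a fixed smooth function equal to 1 for $|x|\le2$ and to 0 for $|x|\ge3$.

For one scale $\ell$ and $\alpha\in\ell\mathbb Z^2$, define the tent functions

$$
u_\alpha(x)=\prod_{i=1,2}(1-|x_i-\alpha_i|/\ell)_+ .
$$

They satisfy $\sum_\alpha u_\alpha=1$ and $\sum_\alpha u_\alpha(x)\alpha=x$. Let $\psi_\alpha$ be $\chi-\chi_\alpha$ multiplied by a cutoff which equals 1 on $B(\alpha,\ell)$, vanishes outside $B(\alpha,2\ell)$, and has slope at most $1/\ell$. Then $|\psi_\alpha|\le C\ell/r$ and $|d\psi_\alpha|\le C/r$. Only $O(r^2/\ell^2)$ of the $\psi_\alpha$ are nonzero, and for these $B(\alpha,10\ell)$ lies in the annulus $r<|x|<4r$. Put

$$
V=R^3(\chi)+\tfrac12\sum_\alpha[j(d\psi_\alpha)\times R(u_\alpha)]^3,\qquad
Q=\tfrac12\sum_\alpha[j(d\psi_\alpha)\times j(du_\alpha)]^3 , \tag{8}
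$$

where $[\cdot]^3$ denotes the third component.

On every bond touching the support of $u_\alpha$ we have $d\psi_\alpha=d\chi$. Hence

$$
\sum_\alpha\epsilon_{3bc}R^c(u_\alpha)j^b(d\psi_\alpha)=\epsilon_{3bc}R^cj^b(d\chi)=2j^3(d\chi).
$$

The terms linear in $j$ therefore cancel in $\delta V$. We obtain $\delta V=-Q$, that is, $\langle Qf\rangle=\langle Vf\rangle$.

Let $V_i,Q_i$ be these objects at scale $\ell_i$. The main estimate is

$$
\Big\langle\Big(\sum_{i=1}^NQ_i\Big)^2\Big\rangle\le CN^{3/2}, \tag{9}
$$

with $C$ independent of $N$ and $r$. To prove it, introduce at each scale the site functions

$$
\beta_x=\sum_\alpha u_\alpha(x)\psi_\alpha,\qquad
\omega_e=\tfrac12\sum_\alpha\big[(du_\alpha)_e\,\psi_\alpha-(d\psi_\alpha)_e\,u_\alpha\big].
$$

They are supported within $C\ell$ of $x$ and of $e$, respectively, and they obey

$$
|\beta_x|\le C\ell/r,\qquad |d\omega_e|\le C/(r\ell),\qquad (d\omega_e)_e=0 .
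$$

In this notation $V=\sum_xh_x\cdot R_x$, with $h_x=\chi_x\hat z+\frac12\hat z\times j(d\beta_x)$. For any vector field $V'$, the product rule gives $V'Q=\sum_e[j(d\omega_e)\times V'j_e]^3$.

Fix $m$, and set $\tilde\omega_e=2\sum_{i>m}\omega_e^{(i)}$ and $\hat\omega_e=\omega_e^{(m)}+\tilde\omega_e$. For $i\le i'$, the scalar product of $d\omega_e^{(i)}$ and $d\omega_e^{(i')}$ is $O(\ell_i/(r^2\ell_{i'}))$. Thus $|d\hat\omega_e|_2$ and $|d\tilde\omega_e|_2$ are at most $C\sqrt N/r$. The left side of Eq. (9) is the sum over $m$ of

$$
\Big\langle V_m\Big(Q_m+2\sum_{i>m}Q_i\Big)\Big\rangle=\sum_e\big\langle[j(d\hat\omega_e)\times V_mj_e]^3\big\rangle . \tag{10}
$$

Only $O(r^2)$ bonds contribute. With $h$ and $\beta$ taken at scale $\ell_m$,

$$
V_mj_e=\chi_x\,\hat z\times j_e+\big((h_y-h_x)\cdot R_y\big)j_e+\tfrac12\big(\hat z\times j(d\beta_x)\big)\times j_e . \tag{11}
$$

We show that each of these three terms contributes $O(\sqrt N)$ to Eq. (10).

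The first term contributes $\sum_e\chi_x\sum_{a=1,2}\langle j^a(d\hat\omega_e)j^a_e\rangle$. This vanishes by Eqs. (4) and (5), because $(d\hat\omega_e)_e=0$.

For the second term, Eq. (6) gives $\|h_y-h_x\|_2\le C/r$ and $\|j(d\hat\omega_e)\|_2\le C\sqrt N/r$. The Schwarz inequality gives the required bound.

The third term contributes a fixed combination of the sums $\sum_e\langle j^a(d\beta_x)j^b(d\hat\omega_e)j^c_e\rangle$. The part containing $\omega_e^{(m)}$ equals

$$
\tfrac12\sum_{\alpha,\alpha'}\Big\langle j^a(d\psi_\alpha)\big[j^b(d\psi_{\alpha'})\,j^c(u_\alpha du_{\alpha'})-j^b(du_{\alpha'})\,j^c(u_\alpha d\psi_{\alpha'})\big]\Big\rangle .
$$

Only pairs with $|\alpha-\alpha'|\le4\ell_m$ occur. Each is $O(\ell_m^2/r^2)$ by Eqs. (6) and (7) and Hölder's inequality, so this part is $O(1)$.

In the part containing $\tilde\omega_e$, Eq. (4) turns the summand into

$$
\big\langle j_e^c\,R^a(\beta_x)j^b(d\tilde\omega_e)\big\rangle+\big\langle j^b(d\tilde\omega_e)\,R^a(\beta_x)j_e^c\big\rangle .
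$$

The first average is bounded by $C\ell_m^2(\ell_m/r)/(r\ell_{m+1})=C/r^2$. In the second, only the values of $\beta_x$ at the ends $z$ of $e$ matter. Since the tents reproduce linear functions,

$$
\beta_x(z)=\chi_z-\sum_\alpha u_\alpha(x)\chi_\alpha=O(1/r+\ell_m^2/r^2)=O(1/r).
$$

The second average is therefore $O(\sqrt N/r^2)$. Summing over $e$ and $m$ proves Eq. (9).

Let $F$ be a covariant function of the spins in $B(0,r)$. Every $V_i$ acts on it as $R^3$, so

$$
|\hat z\times\langle F\rangle|=\Big|\Big\langle F\,N^{-1}\sum_iQ_i\Big\rangle\Big|\le CN^{-1/4}\sup|F| .
$$

The same holds for the other axes. Fix $N$ so large that $|\langle F\rangle|\le\sup|F|/25$. As a function of the frozen spins, $\langle F\rangle$ is again covariant and is supported in $B(0,5r)$, so the argument can be repeated. Along the radii $r=5^i\ell_N^2$ we obtain, for a bond $e$ starting at the origin,

$$
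\sup_{\text{frozen spins}}|\langle j_e\rangle_{B(0,4r)}|\le C/r^2 . \tag{12}
$$

We next express the current as a divergence, in the spirit of Varadhan's non-gradient method [14]. A quadratically convergent iteration makes the remainder uniformly small.

The *support* of a function or vector field is the set of spins that it depends on or moves. For functions we use the submultiplicative norm

$$
[\![f]\!]=\sup|f|+\eta\sum_x\sup|\nabla_xf| ,
$$

with $\eta>0$ chosen below. Vector fields are kept as explicit combinations of the $R^a_x$. The norm of a vector field, or of a triple, is the sum of the norms of its coefficients.

For $\lambda_k=5^k\lambda_0$ we construct covariant vector fields $Y_e^{(k)}$ and functions $q_e^{(k)}$, supported within $\lambda_k$ of each end of $e$, such that

$$
\delta Y^{(k)}_e=j_e-q_e^{(k)} . \tag{13}
$$

Let $\rho_k=\sup_e[\![q_e^{(k)}]\!]$.

To start, take $\lambda_0=5r$ and let $q_e^{(0)}$ be the conditional average in Eq. (12), translated to $e$. On the spins in that box, solve $\delta(\nabla F^a)=j^a_e-q_e^{(0)a}$ with zero conditional mean. This is an elliptic equation on a compact connected manifold, and its right side has zero mean. The solution is unique, hence covariant, and it is smooth in all spins, including the frozen ones. Let $Y_e^{(0)a}$ be its gradient in the box. By Eq. (12), we can choose $r$ large and then $\eta$ small so that $135\lambda_0\rho_0\le1/2$.

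At stage $k$, omitting the index, define the corrected rotations

$$
X(\varphi)=R(\varphi)+Y(d\varphi),\qquad\delta X(\varphi)=-q(d\varphi). \tag{14}
$$

Here $Y(A)$ and $q(A)$ are defined like $j(A)$. For a site $x$ put $X_B=X(1_B)$, with $B=B(x,3\lambda_k)$. At most $54\lambda_k$ bonds cross the boundary of $B$, and the supports of their $Y_e$ avoid $B(x,\lambda_k)$. Thus $X_B$ acts as $R$ on anything supported in $B(x,\lambda_k)$.

For $e=(x,y)$, covariance now gives $\delta(q_e\times X_B)=2q_e-q_e\times q(d1_B)$. Equation (13) and the support condition are therefore preserved by

$$
Y_e^{(k+1)}=Y_e+\tfrac12\,q_e\times X_B,\qquad q_e^{(k+1)}=\tfrac12\,q_e\times q(d1_B). \tag{15}
$$

We have $\rho_{k+1}\le27\lambda_k\rho_k^2$, whence

$$
135\lambda_k\rho_k\le2^{-2^k}.
$$

Call a sequence *fast* if it is $O(\lambda_k^{-p})$ for every $p$. Then $\rho_k$ is fast. With $y_k=\sup_e[\![Y_e^{(k)}]\!]$, we have $[\![X_B]\!]\le C\lambda_k^2(1+y_k)$, and the increment of $Y_e$ has norm at most $C\lambda_k^2\rho_k(1+y_k)$. So $y_k$ is bounded and the increments are fast.

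The same iteration shows that the corrected rotations are themselves divergences. For vector fields $V,V'$ define

$$
(V\wedge V')(f,F)=Vf\,V'F-V'f\,VF,
$$

$$
\delta(V\wedge V')=[V,V']+(\delta V)V'-(\delta V')V .
$$

By Eq. (3), any sum $\Omega$ of such products satisfies

$$
\langle f\,(\delta\Omega)F\rangle=-\langle\Omega(f,F)\rangle . \tag{16}
$$

Taking $f=1$ shows that $\delta\delta\Omega=0$.

We construct covariant $\Omega_x^{(k)}$ and $W_x^{(k)}$, supported in $B(x,\lambda_k)$, with

$$
X^{(k)}(1_x)=\delta\Omega_x^{(k)}+W_x^{(k)}, \tag{17}
$$

starting from $\Omega^{(0)}_x=0$. Note that Eq. (17) implies $\delta W_x=-q(d1_x)$. Put $\Gamma_x^a=\epsilon_{abc}X_B^b\wedge W_x^c$. Covariance gives

$$
\delta\Gamma_x=-2W_x+\delta X_B\times W_x+\delta W_x\times X_B .
$$

Hence Eq. (17) is preserved by $\Omega_x^{(k+1)}=\Omega_x-\frac12\Gamma_x$ and

$$
W_x^{(k+1)}=-\tfrac12\,q(d1_B)\times W_x-\tfrac12\,q(d1_x)\times X_B+(Y^{(k+1)}-Y^{(k)})(d1_x).
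$$

The norms $z_k=\sup_x[\![W_x^{(k)}]\!]$ obey $z_{k+1}\le27\lambda_k\rho_kz_k+C\lambda_k^2\rho_k$. They are therefore bounded, and the same inequality then shows that they are fast. The increments of $\Omega_x$ have size at most $C\lambda_k^2z_k$, which is also fast.

We return to the torus. Finitely many sizes $L$ cause no difficulty: (A) then follows from $|R^af|\le L|\nabla f|$, and (B) from the Poincaré inequality on a compact connected manifold. For large $L$, stop the iteration at the last $k$ with $\lambda_k\le L/10$, and drop the index. The local identities hold on the torus, and $L^2(\rho_k+z_k)\le C$.

In $\sum_x|\Omega_x(f,F)|$, the Schwarz inequality bounds the contribution of the $i$th increment by $C\lambda_i^4z_i|\nabla f||\nabla F|$. This is summable in $i$. Also $\sum_x|W_xF|\le C|\nabla F|$. Equations (16) and (17) thus give

$$
|\langle f\,X^3(\varphi)F\rangle|\le C\sup|\varphi|\,\big(D(f)^{1/2}+\|f\|_2\big)D(F)^{1/2}. \tag{18}
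$$

No factor of the volume appears, even when every spin is rotated.

Inequality (A) now follows. The operator $-\delta\nabla$, whose quadratic form is $D$, commutes with global rotations. Each spin-$n$ multiplet of its eigenfunctions contains an $f$ with $R^3f=inf$. Since $R^3=X^3(1)$, Eq. (18) applied to $\bar f$ and $f$ yields

$$
n\|f\|_2^2\le CD(f)+\tfrac12\|f\|_2^2 .
$$

Every eigenvalue in the spin-$n$ sector is thus at least $n/(2C)$. This proves Eq. (1).

We turn to (B), for which we may take $f$ real. We transport the Gibbs measure while a twist is switched on. This combines Moser's flow method [15] with a classical analogue of quasi-adiabatic flux insertion [16]. Define

$$
H_A=\sum_eU(S_x\cdot g_{A_e}S_y),\qquad(G_\varphi S)_x=g_{\varphi_x}S_x ,
$$

so that $H_A\circ G_\varphi=H_{A+d\varphi}$.

Cut the torus between columns $m-1$ and $m$, where $0\le m<L$ will be chosen later. Let $\kappa_e=2\pi$ on the $2L$ cut bonds and $\kappa_e=0$ elsewhere. Let $\nu_e=2\pi/L$ on all bonds joining different columns and $\nu_e=0$ elsewhere. Put $\varphi_x=2\pi x_1/L$, with $m\le x_1<m+L$. Then

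$$
\Theta=G_\varphi,\qquad d\varphi=\nu-\kappa,\qquad|\varphi|\le4\pi .
$$

The Hamiltonians $H_s=H_{s\kappa}$, $0\le s\le1$, form a closed loop, with $H_0=H_1=H$.

In any box of radius $L/10+1$ we have $s\kappa=d\vartheta$ for some $\vartheta$, so $H_s=H\circ G_\vartheta$ there. Pull back the *third* components of $j_e,q_e,Y_e,\Omega_x,W_x$ by $G_\vartheta$, and mark the results with a subscript $s$. Third components are invariant under global rotations about $\hat z$, so the additive constant in $\vartheta$ does not matter. Equations (13), (14) and (17) then hold for $H_s$, and the norms change by bounded factors. Consequently Eq. (18) holds for $X_s$, with the average $\langle\cdot\rangle_s=\mathcal Z^{-1}\int\cdot\;e^{-H_s}dS$. Moreover $\partial_sH_s=j_s(\kappa)$.

Two facts about the flow $\Phi_s$ of a time-dependent vector field $V_s$ will be used. First, suppose that Hamiltonians $\tilde H_s$, with $\tilde H_0=H$, satisfy

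$$
|\operatorname{div}V_s-V_s\tilde H_s-\partial_s\tilde H_s|\le C . \tag{19}
$$

The expression inside the bars is the derivative of $\ln\operatorname{Jac}\Phi_s-\tilde H_s\circ\Phi_s$ along the flow. Hence $\Phi_s$ carries $\mu$ to a measure whose density is within a factor $e^{\pm C}$ of $\mathcal Z^{-1}e^{-\tilde H_s}$.

Second, our flows obey a bound of Lieb–Robinson type [17]. Let $w(x)=(1+|x|)^{-3}$, and write $Y_{s,e}=\sum_xv_{e,x}\cdot R_x$. Since the increments of $Y$ are fast,

$$
\sup|v_{e,x}|\le Cw(x-x_e),\qquad\sum_e\sup|\nabla_yv_{e,x}|\le Cw(x-y), \tag{20}
$$

where $x_e$ is the starting point of $e$. Let $V_s=Y_s(A)$ with $|A_e|\le2\pi$, possibly with $R^3(\varphi)$ added. Its flow has the form $\dot S_x=v_x(S)\times S_x$. A tangent vector $\xi$ therefore obeys $|\partial_s|\xi_x||\le C\sum_yw(x-y)|\xi_y|$. Since $w*w\le Cw$ uniformly in $L$, iteration gives

$$
|\xi_x(s)|\le C\sum_yw(x-y)|\xi_y(s')|,\qquad s,s'\in[0,1]. \tag{21}
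$$

In particular, the differential of $\Phi_s\circ\Phi_{s'}^{-1}$ has bounded operator norm.

Now let $\Phi_s$ and $\Phi'_s$ be the flows of

$$
V_s=Y_s(\kappa),\qquad V'_s=V_s+X_s(\varphi)=R^3(\varphi)+Y_s(\nu).
$$

Both satisfy Eq. (19) with $\tilde H_s=H_s$, the left sides being $|q_s(\kappa)|$ and $|q_s(\nu)|$. In particular $\langle1\rangle_s\le C$. We pass from $f$ to $f\circ\Theta$ in three steps, by way of $f\circ\Phi_1$ and $f\circ\Phi'_1$.

The first step carries a vortex along the cut. Two cut bonds start at each site $(m-1,i)$, $0\le i<L$. On them set

$$
\kappa^t_e=2\pi\min\{1,(t-i)_+\},\qquad0\le t\le L,
$$

and set $\kappa^t=0$ off the cut. Let $\Psi_t$ be the flow of $Y_s(\kappa^t)$ from $s=0$ to $s=1$. Then $\Psi_0$ is the identity and $\Psi_L=\Phi_1$. Physically, $\Psi_t$ creates a vortex at each end of a segment of length $t$.

With $\tilde H_s=H_{s\kappa^t}$, the expression in Eq. (19) is

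$$
\big(j_s(\kappa^t)-\partial_s\tilde H_s\big)-q_s(\kappa^t)-Y_s(\kappa^t)(\tilde H_s-H_s).
$$

The first term involves at most two bonds, and the second is bounded. The difference $\tilde H_s-H_s$ involves only cut bonds with $i>t-1$. By Eq. (20), the third term is therefore at most

$$
C\sum_{i<t}\ \sum_{i'>t-1}w\big((0,i-i')\big)\le C ,
$$

because only $O(1+n)$ of these pairs lie at distance $n$ on the ring. So Eq. (19) holds uniformly in $t$.

At $s=1$, $\tilde H_1$ differs from $H$ on at most two bonds. Thus $\Psi_t$ carries $\mu$ to a measure bounded by $C\mu$, *however far apart the two vortices are*. This step uses the finiteness of the vortex core energy.

For non-integer $t$, the field $\partial_tY_s(\kappa^t)$ involves just two bonds. Variation of constants, with Eqs. (20) and (21), gives

$$
|\partial_t(\Psi_tS)_x|\le Cw\big(x-(m,\lfloor t\rfloor)\big).
$$

Integrating over $t$ and using the density bound, we get

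$$
\|f\circ\Phi_1-f\|_2\le C\sum_x\frac{\|\nabla_xf\|_2}{(1+|x_1-m|)^2}
\le C\Big(L\sum_x\frac{\|\nabla_xf\|_2^2}{(1+|x_1-m|)^2}\Big)^{1/2}.
$$

The last bracket, averaged over the $L$ positions of the cut, is at most $CD(f)$. We can therefore choose $m$ so that

$$
\|f\circ\Phi_1-f\|_2^2\le CD(f). \tag{22}
$$

The second step compares the two flows. Put

$$
f_s=f\circ\Phi_1\circ\Phi_s^{-1},\qquad f'_s=f\circ\Phi'_1\circ(\Phi'_s)^{-1},\qquad\Delta_s=f_s-f'_s .
$$

By Eq. (21) and the density bounds, $\langle|\nabla f_s|^2\rangle_s$ and $\langle|\nabla f'_s|^2\rangle_s$ are at most $CD(f)$. We also have $(\partial_s+V_s)\Delta_s=X_s(\varphi)f'_s$. Integration by parts gives

$$
\frac{d}{ds}\langle\Delta_s^2\rangle_s=2\langle\Delta_s\,X_s(\varphi)f'_s\rangle_s-\langle q_s(\kappa)\Delta_s^2\rangle_s .
$$

By Eq. (18), the right side is at most $CD(f)+C\langle\Delta_s^2\rangle_s$ in absolute value. Since $\Delta_1=0$, Gronwall's inequality yields

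$$
\|f\circ\Phi_1-f\circ\Phi'_1\|_2^2\le CD(f). \tag{23}
$$

The third step uses the path $\Xi_s=G_{(1-s)\varphi}\circ\Phi'_s$, which leads from $\Theta$ to $\Phi_1'$. The term $R^3(\varphi)$ cancels in its velocity, leaving a rotated copy of $Y_s(\nu)$. Hence

$$
|\partial_s(f\circ\Xi_s)|\le\frac CL\sum_x|\nabla_xf|\circ\Xi_s\le C|\nabla f|\circ\Xi_s .
$$

The image of $\mu$ under $\Xi_s$ has density at most $Ce^{H-H_{b\nu}}$ relative to $\mu$, where $b=s-1$. Taylor's formula gives $|H-2H_{b\nu}+H_{2b\nu}|\le C|\nu|_2^2\le C$. Therefore

$$
\big\langle e^{2(H-H_{b\nu})}\big\rangle\le\frac C{\mathcal Z}\int e^{-H_{2b\nu}}dS=\frac C{\mathcal Z}\int e^{-H_{2b\kappa}}dS\le C .
$$

The last inequality holds because $H_{2b\kappa}$ is one of the $H_s$. By the Schwarz inequality, every $F$ obeys

$$
\|F\circ\Xi_s\|_1\le C\|F\|_2,\qquad\text{and in particular}\qquad\|F\circ\Theta\|_1\le C\|F\|_2 . \tag{24}
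$$

Taking $F=|\nabla f|$ and integrating over $s$ gives $\|f\circ\Theta-f\circ\Phi'_1\|_1\le CD(f)^{1/2}$. Together with Eqs. (22) and (23), this proves (B).

We now apply (A) and (B) to dynamics. Let $P_tF(S)$ be the expectation of $F$ at time $t$, starting from $S$. The stochastic Landau–Lifshitz–Gilbert equation has the generator $\mathcal A+\zeta\,\delta\nabla$, with a fixed damping $\zeta>0$ on which the constants may now depend. The precession $\mathcal A$ preserves $\mu$ and commutes with rotations. Langevin dynamics is the case $\mathcal A=0$. In both cases

$$
-\frac d{dt}\|P_tF\|_2^2=2\zeta D(P_tF). \tag{25}
$$

A similar bound holds for heat-bath sweeps over the three sublattices, with $L$ a multiple of 3. Let $E_i$ be the conditional expectation that resamples sublattice $i$, and let $F_0=F$ and $F_i=E_iF_{i-1}$. On sublattice $i$ we have $\nabla_xF_i=0$. Elsewhere,

$$
\nabla_xF_i=E_i\nabla_xF_{i-1}-\operatorname{Cov}_i(F_{i-1},\nabla_xH).
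$$

The resampled spins are conditionally independent. So $\operatorname{Var}_i(\sum_x\xi_x\cdot\nabla_xH)\le C\sum_x|\xi_x|^2$ for any tangent vectors $\xi_x$ at the other sites. By duality, the squared covariances sum to at most $C\operatorname{Var}_iF_{i-1}$, whose average is $C(\|F_{i-1}\|_2^2-\|F_i\|_2^2)$. Each gradient is reset to zero once during a sweep, and consequently

$$
D(P_1F)\le C\big(\|F\|_2^2-\|P_1F\|_2^2\big). \tag{26}
$$

This remains true if each sweep is followed by over-relaxation moves, such as those used in ref. [4]. They are $L^2$ contractions that commute with rotations.

For all these dynamics, Eq. (1) combined with Eq. (25) or (26) gives

$$
\|P_tF\|_2\le e^{-t/\tau}\|F\|_2 \tag{27}
$$

whenever the rotational average of $F$ vanishes, with $\tau<\infty$ independent of $L$. This covers the spin, the vector chirality and the quadrupole moment at every wave vector. The constants can be chosen uniformly for $T\ge T_0>0$, because one $\lambda_0$ serves the whole range and the initial data of the iteration depend smoothly on $J/T$. The spin correlation time therefore cannot diverge at a positive temperature.

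Spatial decay follows by the usual finite-propagation argument [18]. For Langevin dynamics and functions $f,F$ of single spins at distance $d$, that argument gives $|\langle fF\rangle-\langle P_tf\,P_tF\rangle|\le Ce^{Ct-cd}$. Taking $t$ to be a small multiple of $d$ and using Eq. (27) gives $|\langle S_x\cdot S_y\rangle|\le Ce^{-c|x-y|}$. The first property of the spin gel is thus confirmed.

The second property is excluded by (B). Combining Eq. (2) with Eq. (25) gives, for *every* observable $F$,

$$
\int_0^\infty\|(P_tF)\circ\Theta-P_tF\|_1^2\,dt\le C\|F\|_2^2 . \tag{28}
$$

For Monte Carlo dynamics, Eq. (26) gives the same bound with a sum over $t\ge1$. A sample and its twisted copy thus lead to nearly the same expectation of any given bounded observable within a time independent of $L$.

To state this in terms of sectors, let $\sigma(S)=\pm1$ be any proposed winding label. It may be nonlocal and may use any rule for pairing off vortices. We require only that $\sigma(\Theta S)=-\sigma(S)$ with probability at least $1/2$. By Eq. (28), there is a time $t\le t_0$, with $t_0$ independent of $L$ and $\sigma$, at which $\|(P_t\sigma)\circ\Theta-P_t\sigma\|_1\le1/2$. Equation (24) then gives

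$$
1\le\|\sigma\circ\Theta-\sigma\|_1\le\tfrac12+C\|P_t\sigma-\sigma\|_2 .
$$

By Jensen's inequality, the equilibrium dynamics satisfies

$$
\operatorname{Prob}\big[\sigma(S(t))\ne\sigma(S(0))\big]\ge\tfrac14\|P_t\sigma-\sigma\|_2^2\ge c>0 . \tag{29}
$$

No winding label becomes conserved as $L\to\infty$, at any $T>0$. By contrast, logarithmically bound vortices would require a time growing as a power of $L$ to change the sector.

Finally, we comment on the scope of these results and on experiment. We have not proved that the free energy is analytic. A singularity involving only rotation-invariant quantities is not excluded. What is excluded is that such a singularity is accompanied by a diverging spin correlation time, or leads to a phase with frozen $Z_2$ sectors.

Our constants are very large at low temperature and are not quantitative estimates. There is no conflict with the sharp change seen near $0.285J$ in ref. [4], for sizes up to $L=1536$. Nor do the results deny that a rapid loss of thermally excited vortices may cause the slowing down in NaCrO$_2$ and NiGa$_2$S$_4$. Within the isotropic classical model, however, that slowing down always ends at a finite relaxation time, for the spins and for the winding sectors alike.
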